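\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{{\varepsilon}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cG}{{\mathcal{G}}}
\newcommand{\cI}{{\mathcal{I}}}
\newcommand{\cK}{{\mathcal{K}}}
\newcommand{\cL}{{\mathcal{L}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bb}{{\mathbf{b}}}
\newcommand{\fm}{{\mathfrak{m}}}
\newcommand{\EE}{{\mathbb{E}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
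\DeclareMathOperator{\dist}{dist}

\title[Oscillation of the mean field for coupled tent maps]
{Harmonic oscillation of the mean field for typical weakly coupled tent maps.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ tent maps of slope $s$ be coupled through their mean field with strength $\eps$, and equip the system with an absolutely continuous invariant measure. We describe the mean field in the limit $N\to\infty$, for almost every $s\in(\sqrt2,2)$ and every sufficiently small $\eps>0$. With probability one, and at all times, it is close to a sinusoid of nonzero amplitude. The frequency nearly maximizes an explicit function attached to a single tent map, and the amplitude is $\exp(-(\Gamma(s)+o(1))/(\eps^2|\log\eps|))$ with an explicit $\Gamma(s)>0$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

One expects a large collection of chaotic units which barely interact to be at rest on the macroscopic level, since the individual fluctuations should cancel. Kaneko \cite{Ka1} found numerically that this can fail for globally coupled maps. Pikovsky and Kurths \cite{PK} attributed the effect to a collective motion which survives in the limit of infinitely many units.

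The simplest system where it is seen consists of coupled tent maps,
\begin{equation}\label{Model}
x_i\mapsto 1-s|x_i|-\eps h(x),\qquad h(x)=\frac1N\sum_{j=1}^N|x_j|,\qquad x\in[-1,1]^N,
\end{equation}
where $\sqrt2<s<2$ and $\eps>0$ is small.\footnote{Kaneko writes $x_i\mapsto(1-\kappa)f(x_i)+\frac\kappa N\sum_jf(x_j)$ with $f(x)=1-a|x|$. This is \eqref{Model} with $s=(1-\kappa)a$ and $\eps=\kappa a$.} For each $N$ this system has a mixing absolutely continuous invariant probability measure (a.c.i.m.) \cite{Ke1}. Nevertheless, in simulations with large $N$ the mean field $h$ performs a motion which looks quasiperiodic \cite{Ka2, CM, NK}. Just \cite{J} singled out the explanation of this motion as a challenge. Formal and numerical arguments of Ershov and Potapov \cite{EP}, Chawanya and Morita \cite{CM}, and Nakagawa and Komatsu \cite{NK} suggest that for typical slopes it is present at \emph{every} positive coupling, with amplitude about $e^{-C/\eps^2}$.

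The rigorous results on this model point in the opposite direction. Keller \cite{Ke2} studied the limits of the a.c.i.m.\ as $N\to\infty$. He proved that at weak coupling there is no collective motion for smooth expanding circle maps, nor for mixing tent maps whose critical orbit ends at a fixed point. For other models, several stationary states are known to coexist if the coupling is strong enough \cite{BKZ}, and for a self-consistent family of $\beta$-maps they coexist at any coupling \cite{Se}. See \cite{Ta} for a survey.

In this paper we show that the predicted motion occurs for almost every slope and all small couplings, and that the a.c.i.m.\ of a large system is concentrated on it. We also find its shape, its frequency and its amplitude.

Our starting point is the idea which Contreras and Dolgopyat \cite{CD} used to obtain Whitney expansions of invariant densities. The jumps of the density lie on the critical orbit and decay exponentially \cite{B}. Hence only about $|\log\delta|$ iterates matter at scale $\delta$, provided that the critical orbit does not approach the relevant point too fast. We apply this, at the turning point, to the response of the density to a time dependent field. The response has no useful linearization, but at each scale it is almost linear, and it is described by a polynomial whose degree is the logarithm of the scale. The collective motion appears at the scale where a zero of this polynomial enters the unit disc.

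To state the results, let $T(y)=1-s|y|$, let $\rho$ be its invariant density, and put
$$\fm=\int|y|\rho\,dy,\qquad \phi(y)=\fm-|y|,\qquad c_j=T^j(0),\qquad D_j=(T^{j-1})'(c_1).$$
If $0$ is not periodic, the jumps of $\rho$ are described by the numbers $\alpha_j=\alpha_1/D_j$, $j\geq1$, where $\alpha_1=(\sum_{j\ge1} c_j/D_j)^{-1}$. Define
$$\sigma(\theta)=\sum_{k\in\ZZ}e^{ik\theta}\int\phi\cdot(\phi\circ T^{|k|})\,\rho\,dy,\qquad
v(\theta)=\Big|\sum_{j\ge1}\alpha_je^{ij\theta}\Big|^2\sigma(\theta),$$
$$V=\max_\theta v(\theta),\qquad \Gamma(s)=\frac{\log s}{2V}.$$
Both factors of $v$ are nonnegative, real analytic and not identically zero, so $V>0$. Since $v(0)=0$, the maximum is attained at finitely many points of the circle.

For each $N$ choose an a.c.i.m.\ $\mu_N$ of \eqref{Model}. Under $\mu_N$ the successive values of $h$ form a stationary process, which we extend to negative times. A \emph{limit mean field} is a limit in law $(h_n)_{n\in\ZZ}$ of these processes along a sequence $N\to\infty$. Such limits exist by compactness. If there were no collective motion, $h_n$ would be the constant $h_*=\fm/(1+\eps\fm)$.

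\begin{theorem}\label{Main}
For Lebesgue almost every $s\in(\sqrt2,2)$ and every $\eta>0$ there is $\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, let $K=\lfloor\eps^{-2}\rfloor$, and let $(h_n)$ be any limit mean field. Then almost surely there are a frequency $\theta\in(0,\pi)$, amplitudes $A_n>0$ and phases $\varphi_n$ such that for all $n\in\ZZ$:
\begin{itemize}
\item[(A)] the motion is harmonic,
$$\frac1K\sum_{n-K<j\le n}\big|h_j-h_*-A_n\cos(j\theta+\varphi_n)\big|^2\le\eps^{1/2}A_n^2;$$
\item[(B)] the frequency satisfies $v(\theta)\ge(1-\eta)V$;
\item[(C)] the amplitude satisfies
$$\exp\Big(-\frac{\Gamma(s)+\eta}{\eps^2|\log\eps|}\Big)\le A_n\le\exp\Big(-\frac{\Gamma(s)-\eta}{\eps^2|\log\eps|}\Big).$$
\end{itemize}
\end{theorem}

Thus the exponent predicted in \cite{EP} is correct up to a logarithmic factor. For the quantity measured in the simulations we obtain the following.

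\begin{corollary}\label{Variance}
For almost every $s\in(\sqrt2,2)$, both the lower and the upper limit of $\Var_{\mu_N}(h)$ as $N\to\infty$ have the form
$$\exp\Big(-\frac{2\Gamma(s)+o(1)}{\eps^2|\log\eps|}\Big),\qquad\eps\to0.$$
\end{corollary}

\begin{remark}
We do not claim exact quasiperiodicity, since $A_n$ and $\varphi_n$ may drift slowly. The proof gives no explicit value of $\eps_0$. Exceptional slopes have to be expected in view of \cite{Ke2}.
\end{remark}

The plan of the paper is the following.

Section \ref{Preliminary} introduces the transfer operators and proves the expansion at a fixed scale.

Section \ref{Zeros} studies the resulting polynomials for typical slopes. They behave like the random polynomials of Salem and Zygmund \cite{SZ}. The main point is that their first zeros reach the unit circle one conjugate pair at a time, for all small $\eps$ simultaneously.

In Section \ref{Dynamics} we use such an isolated pair to construct a trapping region made of oscillating fields.

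Section \ref{Finite} treats finite $N$. We show that it is exponentially harder to leave the trap than to enter it from a state of rest, and we deduce Theorem \ref{Main}. This comparison follows the scheme of Freidlin and Wentzell \cite{FW}, although our system has no noise.

\section{Preliminaries}\label{Preliminary}

\subsection{Tent maps and transfer operators.}
We restrict $s$ to a compact interval $S_0\subset(\sqrt2,2)$. Choose $\varsigma\in(0,1/10)$ with $s(1+\varsigma)\le2$ on $S_0$, and let $J=[-1-\varsigma,1+\varsigma]$. For $|u|\le\varsigma$ the map $T_u=T+u$ preserves $J$. Let $\cL_u$ be its Perron--Frobenius operator, and let $\cL=\cL_0$. Densities on $J$ are extended by zero, and $\var$ is the variation on the whole line.

In the variables $y=(1+\eps\fm)x$ the system \eqref{Model} becomes
\begin{equation}\label{Normal}
\bT(y)_i=T(y_i)+u(y),\qquad u(y)=\frac\eps N\sum_j\phi(y_j)=-\eps(1+\eps\fm)(h-h_*).
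\end{equation}
For small $\eps$ the map $\bT$ preserves $J^N$, the original phase space lies in the interior of $J^N$, and $|u|\le2\eps$.

\begin{lemma}\label{Memory}
There are $C$ and $\gamma<1$ such that for $s\in S_0$, small $\eps$, and $|u_j|\le2\eps$,
$$\var(\cL_{u_k}\cdots\cL_{u_1}g)\le C\gamma^k\var g\qquad\text{whenever }\int g=0.$$
For arbitrary $g$ the left side is at most $C\var g$.
\end{lemma}

\begin{proof}
This is the usual argument for sequential systems, cf.\ \cite{CR}. The map $T_{u'}T_u$ has three well separated turning points. Hence
$$\var(\cL_{u'}\cL_ug)\le2s^{-2}\var g+C\|g\|_1,$$
which gives the last claim. The interval $[1-s,1]$ absorbs $J$ in bounded time and $T$ is mixing on it. So $\cL$ has a spectral gap in $BV$. If $(s,u)$ changes by $r$, then $\cL_ug$ changes by $O(r\var g)$ in $L^1$. Therefore, for large $k$, a product of $2k$ operators with parameters near a given $(s,0)$ halves the variation of every function of zero mean. Indeed, the first $k$ factors make the $L^1$ norm small, and the next $k$ make the variation small. We conclude by compactness of $S_0$.
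\end{proof}

Suppose that all $c_j\neq0$. Then (cf.\ \cite{B, CD})
\begin{equation}\label{Saltus}
\rho=\sum_{j\ge1}\alpha_j\mathbf 1_{(-\infty,c_j)},\qquad\sum_j\alpha_j=0.
\end{equation}
Indeed, differentiating $\cL\rho=\rho$ we see that the measure $\rho'$ solves the contracting equation $\rho'=T_*(\mathbf 1_{y\ne0}\,\rho'/T')-\alpha_1\delta_{c_1}$ for some constant $\alpha_1$. Thus $\rho'=-\sum\alpha_j\delta_{c_j}$. Since $\rho$ has compact support and integral one, $\sum\alpha_j=0$ and $\sum\alpha_jc_j=1$.

A \emph{field} is a sequence $u\in[-2\eps,2\eps]^{\ZZ}$. Put
$$\cK_n(u)=\eps\lim_{k\to\infty}\int\phi\;\cL_{u_{n-1}}\cdots\cL_{u_{n-k}}\rho\,dy,\qquad e_n=u_n-\cK_n(u).$$
By Lemma \ref{Memory} the convergence is uniform, with error $O(\gamma^k)$. In particular $\cK_n$ is continuous in the product topology. We call $e_n$ the \emph{defect}. The fields with zero defect are the trajectories of the infinite system.

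\subsection{Dependence on the slope.}
We compare the parameter space with the phase space, in the spirit of \cite{Sch}. Let $Q_k=\sum_{j\le k}c_j/D_j$. Differentiating $c_{k+1}=1-s|c_k|$ gives
\begin{equation}\label{Transv}
\frac{dc_n}{ds}=\frac{D_nQ_{n-1}}s .
\end{equation}
Moreover, $Q_k\ge1/10$ for all $k\geq 1$. Indeed, $Q_1=1$, $Q_2=2-1/s$ and $Q_3=3-2/s-1/s^2$ are at least $1$. If $c_3>0$, the fourth term is $(s-1)^2(s+1)/s^3>0$, and the later ones add up to at most $s^{-3}/(s-1)<0.86$ in absolute value. If $c_3<0$, then $s(s-1)>1$, and the terms after the third add up to at most $s^{-2}/(s-1)<0.71$.

It follows by induction that the slopes for which $c_1,\dots,c_{n-1}$ have prescribed signs form an interval, and that $c_n$ is strictly monotone on it.

\begin{lemma}\label{Transfer}
Let $W\subset S_0$ be an interval of length at most $w\le1/n$, where $n\ge2$, and let $s_0\in W$. Let $W'$ consist of the $s\in W$ with $|c_k(s)|>3w$ for $1\le k<n$. There is a map $\pi:W'\to[1-3w,1+3w]$ such that, for the tent map $T$ of slope $s_0$,
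$$|T^{k-1}\pi(s)-c_k(s)|\le3w\quad(1\le k\le n),$$
and $|\pi^{-1}B|\le C|B|$ for all Borel sets $B$.
\end{lemma}

\begin{proof}
Put $y_n=c_n(s)$, $y_k=\mathrm{sgn}(c_k(s))(1-y_{k+1})/s_0$, and $\pi(s)=y_1$. Then $|y_k-c_k|\le(|y_{k+1}-c_{k+1}|+w)/s_0$, so $|y_k-c_k|\le3w$. Hence $y_k$ has the sign of $c_k$ for $k<n$, and $(y_k)$ is an orbit. Different sign sequences give disjoint images. For a fixed sign sequence, $|\pi'|=s_0^{1-n}|dc_n/ds|\ge1/C$ by \eqref{Transv}.
\end{proof}

\begin{lemma}\label{Slow}
For almost every $s\in S_0$ we have $\inf_{j\geq 1}j^2|c_j|>0$.
\end{lemma}

\begin{proof}
For small $b>0$ let $B_n(b)$ be the set of slopes for which $n$ is the first index with $|c_n|<bn^{-2}$. Apply Lemma \ref{Transfer} with $w=bn^{-2}/4$. By Lemma \ref{Memory},
$$|B_n(b)\cap W|\le C\int_{|y|\le7w}\cL^{n-1}\mathbf 1_{[1-3w,1+3w]}\,dy\le Cw(w+\gamma^n).$$
Thus $|B_n(b)|\le C(n^{-2}+\gamma^n)$. Also $|B_n(b)|\to0$ as $b\to0$, because $c_n$ has finitely many zeros. By dominated convergence, $\sum_n|B_n(b)|\to0$.
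\end{proof}

By Lemma \ref{Slow} and Lusin's theorem, it suffices to consider $s$ in a compact set $S\subset S_0$ on which $|c_j|\ge bj^{-2}$ with a fixed $b>0$, and on which $v$ depends continuously on $s$ in the uniform norm. From now on the constants $C,c>0$ may depend on $S$.

\subsection{Expansion at a fixed scale.}
Let $L$ be a large integer, which will be tied to $\eps$ later. Put
$$p=\lceil\log^2L\rceil,\qquad H=\lceil L^{1.1}\rceil,\qquad R=e^{1/H},\qquad\psi=\sum_{j\ge1}\alpha_j\,\phi\circ T^{j-1}.$$
Given real numbers $X_k$, we write
$$F_n(z)=\sum_{k=1}^nX_kz^k,\qquad\Delta_n=1-\eps F_n.$$
For $G(z)=\sum_{k\geq 0} G_kz^k$ let $(G*u)_n=\sum G_ku_{n-k}$.

\begin{proposition}\label{Expansion}
Let $s\in S$, and suppose that
\begin{equation}\label{Close}
\max_{k\le2L}|X_k|\le C,\qquad\sum_{k\le2L}|X_k-\psi(c_k)|\le Cp.
\end{equation}
Let $0\le\ell,\ell'\le2L$ be integers and let $p\le q\le\sqrt L$. There are numbers $r_k\ge0$ with $\sum r_k\le C(q+|\ell-\ell'|)$ such that
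$$|(\Delta_{\ell'}*u)_n-e_n|\le\eps\sum_{k=1}^{3L}r_k|u_{n-k}|+s^{-\ell}e^{-q}$$
for every field $u$ and every $n$ such that $|u_{n-k}|\le s^{-\ell}$ for $1\le k\le H$.
\end{proposition}

For constant perturbations, truncated sums along the critical orbit are used in a similar way in \cite{dLS}.

\begin{proof}
We have $\cL_u\rho=\rho(\cdot-u)$ and $\int\phi\rho=0$. Hence $\cK_n=\eps\sum_{k\ge1}I_k$, where
$$I_k=\int\phi\;\cL_{u_{n-1}}\cdots\cL_{u_{n-k+1}}\big(\rho(\cdot-u_{n-k})-\rho\big)\,dy.$$
Clearly $|I_k|\le C\min(|u_{n-k}|,\gamma^k)$. By \eqref{Saltus},
$$I_k=\sum_j\alpha_j\int_{c_j}^{c_j+u_{n-k}}\phi(T_{u_{n-1}}\cdots T_{u_{n-k+1}}y)\,dy.$$
For $k\le H$, the $i$-th image of the $j$-th interval of integration lies within $Cs^{i-\ell}$ of $c_{j+i}$. Therefore
$$|I_k-\psi(c_k)u_{n-k}|\le Cs^{k-\ell}|u_{n-k}|\qquad(k\le\ell).$$

Now let $\ell<k\le H$. Since $|c_{j+i}|\ge b(4L)^{-2}$ for $i,j\le2L$, the intervals with $j\le2L$ are not folded during the first $i_0=\max(0,\lfloor\ell-\log_s(CL^2)\rfloor)$ steps. After these steps the indicator of each of them has become a function of variation at most $2s^{-i_0}\le CL^2s^{-\ell}$. The terms with $j>2L$ have total variation $O(s^{-2L})$. The whole sum has zero mean, so Lemma \ref{Memory} gives
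$$|I_k|\le CL^2s^{-\ell}\gamma^{k-\ell}.$$
For $k>H$ we use $|I_k|\le C\gamma^k$. Thus the terms with $k>\ell+Cq$ contribute at most $s^{-\ell}e^{-q}$. For $\ell<k\le\ell+Cq$ we use $|I_k|\le C|u_{n-k}|$. Finally, \eqref{Close} allows us to replace $\psi(c_k)$ by $X_k$ and $\ell$ by $\ell'$.
\end{proof}

\section{Zeros of the truncated response.}\label{Zeros}

\subsection{Stable and unstable levels.}
We say that a level $n\le2L$ is \emph{stable} if $|\Delta_n|\ge\eps L^{0.01}$ on the closed unit disc, and \emph{unstable} otherwise. The goal of this section is the following result.

\begin{proposition}\label{Levels}
Let $\eta>0$ be small. For almost every $s\in S$ and all sufficiently small $\eps$ there are an integer $L$ with $|\eps^2VL\log L-1|\le\eta$, numbers $X_k$ satisfying \eqref{Close}, and a level $n_*\le(1+\eta)L$ with the following properties.
\begin{itemize}
\item[(a)] $|\Delta_n(z)|\le C$ for $|z|\le R$ and $n\le2L$.
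\item[(b)] All $n\le(1-\eta)L$ are stable. Every interval of length $L^{0.1}$ in $[0,n_*]$ contains a stable level.
\item[(c)] If $n\le n_*$ is unstable, then $\Delta_n$ has exactly two zeros $z_n,\bar z_n$ in $|z|\le R$, and $|\Delta_n|\ge cL/H$ on $|z|=R$. Moreover, with $\theta_n=\arg z_n$,
$$|\Delta_n'(z_n)|\ge L/3,\qquad\big||z_n|-1\big|\le L^{-1.4},$$
$$\sin\theta_n\ge L^{-0.02},\qquad v(\theta_n)\ge(1-2\eta)V.$$
\item[(d)] The level $n_*$ is unstable, and $|z_{n_*}|\le1-L^{-1.485}$.
\end{itemize}
\end{proposition}

We first replace the critical value by a random point. Until Subsection \ref{Back}, $s\in S$ is fixed, $x$ is distributed with density $\rho$, and $X_k=\psi(T^{k-1}x)$. We call an event \emph{likely} if its complement has probability at most a negative power of $L$ for large $L$, uniformly in $s\in S$. In this section $\|\cdot\|$ is the maximum over the unit circle, and
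$$t_0=\sqrt{VL\log L}.$$

\subsection{Gaussian estimates.}
The sequence $X_k$ is bounded, stationary and centered. It has exponentially decaying correlations and spectral density $v$. Hence $\Var(\sum w_kX_k)\le V\sum w_k^2$ for real $w_k$, and
\begin{equation}\label{Covariance}
\EE\,F_n(e^{i\theta})F_n(e^{i\theta'})=v(\theta)\sum_{k=1}^ne^{ik(\theta+\theta')}+O(1).
\end{equation}
Let $\cF_n$ be the partition of $J$ into the intervals of monotonicity of $T^n$.

\begin{lemma}\label{Gauss}
(a) If $\beta$ is small and the $w_k$ are real with $|w_k|\le\beta$, then
$$\log\EE\exp\sum_{k\le n}w_kX_k=\frac12\Var\sum_{k\le n}w_kX_k+O(n\beta^3).$$

(b) On each atom of $\cF_n$, the vector $(X_1,\dots,X_n)$ varies by $O(1)$ in $\ell^1$. The conditional law of $T^{n+p}x$ given $\cF_n$ differs from $\rho\,dx$ by $O(\gamma^p)$ in expected total variation.
\end{lemma}

\begin{proof}
(a) The sum equals $\sum_l\tilde w_l\,\phi\circ T^{l-1}$ with $|\tilde w_l|\le C\beta\min(1,s^{n-l})$. Put $g_1=0$ and
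$$\lambda_l=\int e^{\tilde w_l\phi}(\rho+g_l),\qquad\rho+g_{l+1}=\lambda_l^{-1}\cL\big(e^{\tilde w_l\phi}(\rho+g_l)\big).$$
The expectation in question is $\prod\lambda_l$. We have $g_{l+1}=\cL(g_l+\tilde w_l\phi\rho+f_l)$, where $\int f_l=0$, and $\var f_l\le C\beta(\beta+\var g_l)$ as long as $\var g_l\le1$. By induction and Lemma \ref{Memory}, $\var g_l\le C\beta$ and
$$g_l=\sum_{j<l}\tilde w_j\cL^{l-j}(\phi\rho)+O(\beta^2).$$
It remains to sum the identities
$$\log\lambda_l=\tilde w_l\int\phi g_l+\frac12\tilde w_l^2\int\phi^2\rho+O(|\tilde w_l|\beta^2).$$

(b) An atom $P$ has length $O(s^{-n})$, so $X_k$ varies on it by $O((n-k+1)s^{k-n})$. Since $\cL^j\mathbf 1_J$ is bounded, the point $0$ has $O(s^j)$ preimages of order $j$. Hence there are $O(s^n)$ atoms, and
$$\sum_P\var\cL^n(\mathbf 1_P\rho)=s^{-n}\sum_P\var(\mathbf 1_P\rho)\le C.$$
Now apply Lemma \ref{Memory} to each $\cL^n(\mathbf 1_P\rho)-\rho\int_P\rho$.
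\end{proof}

Part (a) and Chernoff's bound have two consequences. First, let $B,y>0$ be fixed and let the $w_k$, $k\le2L$, be bounded. Then for large $L$
\begin{equation}\label{Tail}
\Var\sum w_kX_k\le\frac{BVL}2\quad\Longrightarrow\quad\PP\Big(\sum w_kX_k\ge yt_0\Big)\le2L^{-y^2/B}.
\end{equation}
Second, outside an event of probability $L^{-10}$,
\begin{equation}\label{Increment}
\|F_n-F_m\|\le C\sqrt{(n-m)\log L}+CL^{0.01}\qquad(0\le m\le n\le2L).
\end{equation}
To see this for $n-m\ge L^{0.01}$, take $\beta=C\sqrt{\log L/(n-m)}$ and a net of angles of mesh $L^{-2}$. For shorter intervals the bound is trivial.

By \eqref{Increment} and Bernstein's inequality there is $C_1\geq 1$ such that the functions
\begin{equation}\label{Chart}
\Phi(\zeta)=F_n(ze^{\zeta/L})/t_0,\qquad n\le2L,\quad\big|\log|z|\big|\le1/L,
\end{equation}
satisfy $|\Phi'|,|\Phi''|\le C_1$ for $|\zeta|\le1$. Let $c_0=1/(100C_1)$. We assume that $\eta$ is below a small absolute constant. We then choose $\eta_1\le10^{-4}$ much smaller than $\eta^2$ and $c_0^2$, and $\eta_2$ much smaller than $\eta_1^2$. Put
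$$n_-=\lfloor(1-\eta_2)L\rfloor,\qquad n_+=\lfloor(1+6\eta_2)L\rfloor,\qquad\cI=[t_0,(1+\eta_2)t_0].$$
We shall treat all $t=1/\eps$ in $\cI$ at once.

\subsection{High points.}
Call $\theta$ \emph{high} if $|F_L(e^{i\theta})-t_0|\le\eta_1t_0$.

\begin{lemma}\label{High}
There is a likely event $\Omega$ on which \eqref{Increment} and the following statements hold.
\begin{itemize}
\item[(a)] $\|F_n\|\le(1-\eta_2/4)t_0$ for $n\le n_-$.
\item[(b)] A high $\theta\in[0,\pi]$ is at distance at least $L^{-0.01}$ from $0$ and $\pi$, and
$$v(\theta)\ge(1-\eta)V,\qquad\Big|\frac{e^{i\theta}F_L'(e^{i\theta})}{t_0L}-\frac12\Big|\le\eta.$$
\item[(c)] The distance between two high points of $[0,\pi]$ is at most $c_0/L$ or at least $L^{-0.01}$. An $L^{-0.01}$-separated set of such points has at most $L^{0.001}$ elements.
\item[(d)] $|F_{n_+}(e^{i\theta})-(1+2\eta_2)t_0|\le\eta_2^2t_0$ for some $\theta$.
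\item[(e)] Let $m\le2L$, $|a|=1$, $v(\theta)\ge V/2$ and $\sin\theta\ge L^{-0.02}$. Then for some $n\in[m,m+L^{0.1}/2]$ we have $|\re a(F_n-F_m)(e^{i\theta})|\ge L^{0.03}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a), (b), (c). We use \eqref{Tail} and a union bound. We restrict $\theta$ to a net of mesh $1/(L\log L)$, $n$ to a net of mesh $L/\log L$, and phases $\varphi$ to a net of mesh $1/\log L$. By \eqref{Increment} and Bernstein's inequality this causes errors $o(t_0)$. Below we omit terms $o(1)$ in $B$, in $y$ and in the exponents.

Take first $w_k=\cos(k\theta+\varphi)$ for $k\le n$, where $n\le L$. There are $L^{0.1}$ angles of the net within $L^{-0.9}$ of $\pi\ZZ$. For them $B=2$ and $y=3/4$ give probability $L^{-9/32}$. So it is likely that $|F_n|\le3t_0/4$ at these angles, and we disregard them.

For the remaining angles we may take $B=1-\eta_2$ if $n\le n_-$. Since $(1-\eta_2/4)^2>1-\eta_2$, this proves (a). For $n=L$ we may take $B=v(\theta)/V$, by \eqref{Covariance}. So $\theta$ is high with probability at most $L^{-(1-\eta_1)^2V/v(\theta)}$. This gives the first two claims of (b) and, by Markov's inequality, the last claim of (c).

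Suppose that the last claim of (b) fails at a high point, and let $d=\eta/4$. Then $|\sum_{k\le L}(k/L-1/2)X_ke^{ik\theta}|\ge2dt_0$. So for some $\varphi\in\frac\pi2\ZZ$ the weights
$$w_k=\cos k\theta+d\,(k/L-1/2)\cos(k\theta+\varphi),\qquad k\le L,$$
satisfy $\sum w_kX_k\ge(1-\eta_1+d^2)t_0$. Here $B=1+d^2/12$, so the exponent in \eqref{Tail} exceeds $1$, and this case is excluded.

For two high points $\theta,\theta'$ at distance $r/L$ take $w_k=\cos k\theta+\cos k\theta'$. The exponent in \eqref{Tail} is
$$\frac{2(1-\eta_1)^2}{1+r^{-1}\sin r}.$$
If $c_0\le r\le\log L$, it is at least a constant greater than $1$, and there are $L$ pairs. If $\log L\le r\le L^{0.99}$, it exceeds $1.999$, and there are $L^{1.99}$ pairs. This proves (c).

(d) We use the truncated second moment method. Write $n=n_+$ and $t'=(1+2\eta_2)t_0$. Let $\Theta$ be the set of $\theta\in(0,\pi)\cap\frac{2\pi}n\ZZ$ with $v(\theta)\ge(1-\eta_2)V$. Its cardinality is of order $L$. For $\theta\in\Theta$ put
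$$\lambda_\theta=\frac{2t'}{nv(\theta)},\qquad Y_\theta=\exp\big(\lambda_\theta\re F_n(e^{i\theta})-\lambda_\theta t'/2\big).$$
By \eqref{Covariance}, the real and imaginary parts of the variables $F_n(e^{i\theta})$ have variances $nv(\theta)/2+O(1)$ and covariances $O(1)$. So Lemma \ref{Gauss}(a) shows that $\EE Y_\theta$ and $\EE Y_\theta Y_{\theta'}$, $\theta\ne\theta'$, equal $1+O(L^{-1/3})$.

Let $\tilde Y_\theta$ be $Y_\theta$ times the indicator of $|F_n(e^{i\theta})-t'|\le\eta_2^2t_0$. The same lemma, and Chernoff's bound for the measure $Y_\theta\,d\PP$, show that $\EE\tilde Y_\theta=1+O(L^{-\kappa})$ for some $\kappa>0$. Also
$$\log\tilde Y_\theta\le\frac{t'^2}{nv(\theta)}+3\eta_2^2\log L\le(1-\eta_2/3)\log L.$$
Hence the variance of $\sum_\Theta\tilde Y_\theta$ is at most a negative power of $L$ times the square of its mean. So this sum is likely to be positive.

(e) Split the interval into at least $L^{0.02}/3$ blocks of length $\lfloor L^{0.08}\rfloor$. By \eqref{Covariance} and Lemma \ref{Gauss}(a), the increment over a block is asymptotically Gaussian, with variance of order $L^{0.08}$. So its modulus is below $5L^{0.03}$ with probability at most $1/2$. By Lemma \ref{Gauss}(b), the probability that all increments are below $3L^{0.03}$ is at most $2^{-L^{0.02}/3}+CL\gamma^p$. Now sum over $m$ and over nets of mesh $L^{-2}$ for $a$ and $\theta$.
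\end{proof}

Define the \emph{height} of a point $z$, and the lowest height of a solution, by
$$\chi(z)=t_0L\log|z|,\qquad\chi_n(t)=\min\{\chi(z):F_n(z)=t\}.$$

\begin{lemma}\label{Newton}
On $\Omega$, let $n_-\le n\le n_+$ and $t\in\cI$. Suppose that $|\chi(z)|\le\eta_2t_0$ and $|F_n(z)-t|\le3\eta_2t_0$. Then $\arg z$ is high, and the number $b(z)=t_0L/(zF_n'(z))$ satisfies $|1/b(z)-1/2|\le2\eta$. The equation $F_n=t$ has exactly one solution $z'=ze^{\zeta/L}$ with $|\zeta|\le2c_0$, and
$$\chi(z')=\chi(z)+\re\big[b(z)(t-F_n(z))\big]+O\big(|t-F_n(z)|^2/t_0\big).$$
\end{lemma}

\begin{proof}
By \eqref{Increment} and Bernstein's inequality,
$$\|F_n-F_L\|+\|F_n'-F_L'\|/L\le C\sqrt{\eta_2}\,t_0.$$
So the first two claims follow from the choice of $\eta_2$ and Lemma \ref{High}(b). Thus the function \eqref{Chart} satisfies $|\Phi'-1/2|\le1/10$ for $|\zeta|\le2c_0$. It is injective on this disc, and the image contains $t/t_0$. The last claim is Taylor's formula.
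\end{proof}

We record three consequences, valid on $\Omega$ for $n,n'\in[n_-,n_+]$ and $t,t'\in\cI$.
\begin{itemize}
\item[(Z1)] The solutions of $F_n=t$ with $|\chi|\le\eta_2t_0$ are simple and not real. At most $L^{0.001}$ of them lie in the upper half plane, and the arguments of these are $L^{-0.01}$-separated.
\end{itemize}
Next suppose that $|t-t'|+\|F_n-F_{n'}\|\le D\le L^{0.49}$. Here $F_n$ and $F_{n'}$ may come from different points of $\Omega$.
\begin{itemize}
\item[(Z2)] A solution $z$ of $F_n=t$ with $|\chi(z)|\le L^{0.4995}$ has a \emph{continuation} $z'$ solving $F_{n'}=t'$, with
$$\chi(z')=\chi(z)+\re\big[b(z)\big(t'-t-(F_{n'}-F_n)(z)\big)\big]+O(D^2/t_0).$$
\item[(Z3)] If $\chi_n(t)\ge r$, where $|r|\le L^{0.49}$, then $\chi_{n'}(t')\ge r-CD$.
\end{itemize}
For (Z2) we apply Lemma \ref{Newton} to $F_{n'}$ and use $F_{n'}'(z)-F_n'(z)=O(LD)$. For (Z3), Lemma \ref{Newton} shows that $|F_n-t|>10D$ on the circle of height $r-CD$, and we apply Rouch\'e's theorem.

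On $\Omega$, let $n_*(t)$ be the first $n$ with $\chi_n(t)\le-L^{0.02}$. Parts (a) and (d) of Lemma \ref{High}, together with Lemma \ref{Newton}, give $n_-<n_*(t)\le n_+$. Since $\|F_{n+1}-F_n\|\le C$, (Z3) gives
\begin{equation}\label{Depth}
\chi_n(t)\ge-L^{0.02}-C\qquad(n\le n_*(t)).
\end{equation}

\subsection{The zeros arrive one pair at a time.}
As $n$ grows, the heights of two solutions move like a planar Brownian motion. Up to time $n_*(t)$ this motion stays in a quadrant. The next lemma rests on the classical fact that it is then unlikely to come near the corner.

\begin{lemma}\label{Corner}
Let $\tau=L^{0.47}$. It is likely that for all $t\in\cI$ and all $n\in[n_-,n_*(t)]$, the equation $F_n=t$ has at most one solution in the upper half plane with $\chi\le\tau$.
\end{lemma}

\begin{proof}
Let $l=\lfloor L^{0.9}\rfloor$, $D=C\sqrt{l\log L}$ and $\tau_1=L^{0.499}$. Consider the times $m\in n_-+l\ZZ$ which lie in $[n_-,n_+]$. In each atom of $\cF_m$ which meets $\Omega$ choose a point of $\Omega$, and let $\hat F_m$ be the polynomial $F_m$ of that point. Then $\hat F_m$ is $\cF_m$-measurable, and $\|\hat F_m-F_m\|\le C$ by Lemma \ref{Gauss}(b).

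Let $C_2$ be a large constant. For $\chi_1,\chi_2\ge-2C_2\tau$ put
$$\zeta=e^{-i\pi/4}\big(\chi_1+3C_2\tau+i(\chi_2+3C_2\tau)\big),\qquad U_0(\chi_1,\chi_2)=\big(\re\zeta^{-9/5}\big)^{5/6}.$$
Here $|\arg\zeta|\le\pi/4$ and $|\zeta|\ge\tau$. So $U_0$ is a concave power of a positive harmonic function. With absolute constants,
$$U_0\ge c|\zeta|^{-3/2},\qquad|\nabla^jU_0|\le C|\zeta|^{-3/2-j}\quad(j\le3),$$
$$(\partial_1^2+\partial_2^2)U_0\le-c|\zeta|^{-7/2}.$$
Let $U$ be $U_0$ times a smooth cutoff function of $|\zeta|/\tau_1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

Fix $t\in\cI$. Let $\Upsilon_m$ be the sum of $U(\chi(z_1),\chi(z_2))$ over the pairs of distinct solutions of $\hat F_m=t$ in the upper half plane. We kill this process, that is, set it equal to zero forever, at the first time when the atom misses $\Omega$ or a solution has height below $-C_2\tau$. By Lemma \ref{High}(a), $\Upsilon_{n_-}=0$.

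Suppose that the process is alive at time $m$. By (Z2), every pair which contributes to $\Upsilon_{m+l}$ is the continuation of a pair $z_1,z_2$ at time $m$ with $|\zeta|\le3\tau_1$. The heights change by $\xi_j+O(D^2/t_0)$, where
$$\xi_j=-\re\big[b(z_j)(F_{m+l}-F_m)(z_j)\big].$$
Note that $\tau_1D^2/t_0=o(l)$ and $D^3/\tau=o(l)$. So if \eqref{Increment} holds, the contribution of this pair is at most the quadratic Taylor polynomial of $U$ evaluated at $(\xi_1,\xi_2)$, plus $o(l|\zeta|^{-7/2})$. Since $U\ge0$, this remains true if the process is killed at time $m+l$.

We have $|z_j|^k=1+o(1)$ for $k\le2L$. So Lemma \ref{Gauss}(b), \eqref{Covariance}, Lemma \ref{High}(b), Lemma \ref{Newton} and (Z1) give the conditional moments
$$\EE(\xi_j|\cF_m)=O(p),\qquad\EE(\xi_1\xi_2|\cF_m)=o(l),$$
$$\EE(\xi_j^2|\cF_m)=2Vl\,(1+O(\eta)),$$
up to errors of expectation $O(L^2\gamma^p)$. The constant in $O(\eta)$ is absolute. As $\eta$ is small, the expected change of the contribution is negative if $|\zeta|\le\tau_1$. Otherwise it is $O(l\tau_1^{-7/2})$. By (Z1),
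$$\EE(\Upsilon_{m+l}|\cF_m)\le\Upsilon_m+CL^{0.002}\,l\,\tau_1^{-7/2}+\mathcal E_m,$$
where $\mathcal E_m\geq 0$ and $\EE\mathcal E_m=O(L^{-7})$. Stopping the process when it reaches $c\tau^{-3/2}$, we obtain
$$\PP\big(\max_m\Upsilon_m\ge c\tau^{-3/2}\big)\le C\tau^{3/2}L^{1.002}\tau_1^{-7/2}=CL^{-0.0395}.$$
A net of mesh $\tau$ in $\cI$ has at most $L^{0.031}$ points. So it is likely that $\max_m\Upsilon_m<c\tau^{-3/2}$ for all $t$ in this net.

Finally, suppose that the conclusion of the lemma fails at a point of $\Omega$ for some $t$ and $n$. Pass to the nearest value of $t$ in the net and to the last time $m\le n$. If $C_2$ is large, \eqref{Depth} and (Z3) show that the process is alive at time $m$, and (Z2) provides two solutions with $|\chi|\le C_2\tau$. Hence $\Upsilon_m\ge c\tau^{-3/2}$, where $c$ depends only on $C_2$.
\end{proof}

\subsection{Return to the critical orbit.}\label{Back}

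\begin{proof}[Proof of Proposition \ref{Levels}]
We first check (a)--(d) for the random sequence, on the likely event provided by Lemmas \ref{High} and \ref{Corner}, for all $t=1/\eps\in\cI$ and with $n_*=n_*(t)$.

Part (a) follows from \eqref{Increment}. The levels $n\le n_-$ are stable by Lemma \ref{High}(a). Let $n\le n_*$ be unstable. By the minimum principle and Lemma \ref{Newton}, $\chi_n(t)\le CL^{0.01}$. By \eqref{Depth} and Lemma \ref{Corner}, there is one conjugate pair of solutions with $|\chi|\le CL^{0.02}$, and all other solutions have height above $\tau$. The circle $|z|=R$ has height $t_0L/H$, which lies between $L^{0.4}$ and $L^{0.41}$. So Lemma \ref{Newton} gives $|F_n-t|\ge ct_0L/H$ on this circle. The remaining claims of (c) follow from Lemmas \ref{High}(b) and \ref{Newton}, even with $v(\theta_n)\ge(1-\eta)V$. Part (d) follows from the definition of $n_*$.

Suppose that all levels in $[m,m+L^{0.1}/2]\subset[0,n_*]$ are unstable. Then each $z_n$ in this range is the continuation of $z_m$, and $|\chi(z_n)-\chi(z_m)|\le CL^{0.02}$. On the other hand, (Z2) with $D=CL^{0.1}$ gives
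$$\chi(z_n)-\chi(z_m)=-\re\big[b(z_m)(F_n-F_m)(e^{i\theta_m})\big]+O(1).$$
This contradicts Lemma \ref{High}(e), and (b) follows.

We now pass to the parameter. Split $S_0$ into intervals $W$ of length comparable to, and at most, $w=L^{-10}$. If $W$ meets $S$, fix $s_0\in W\cap S$. For $s\in W\cap S$ we have $|c_j(s)-c_j(s_0)|\le2^jw$. So the signs of $c_j(s)$ and $c_j(s_0)$ agree for $j\le9\log_2L$. As $s>\sqrt2$ and $Q_k\ge1/10$, it follows that
\begin{equation}\label{Alpha}
\sum_j|\alpha_j(s)-\alpha_j(s_0)|=O(L^{-4}).
\end{equation}

In the rest of the proof $T$, $\rho$, $X_k$ and $\cI$ refer to the slope $s_0$. Let $\cG$ be a compact set of points $x$ for which (a)--(d) hold for all $t\in\cI$, with $\int_\cG\rho\ge1-L^{-\kappa}$, $\kappa>0$. By invariance, $T^p\cG$ has at least the same measure. Let $\pi$ be given by Lemma \ref{Transfer} with $n=3L$. The set of $s\in W\cap S$ with $T^p\pi(s)\notin T^p\cG$ has measure at most
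$$C\int_{J\setminus T^p\cG}\cL^p\mathbf 1_{[1-3w,1+3w]}\,dy\le C(wL^{-\kappa}+\gamma^p)\le CwL^{-\kappa}.$$
For every other $s\in W\cap S$ choose $x\in\cG$ with $T^px=T^p\pi(s)$. By \eqref{Alpha} and Lemma \ref{Transfer}, for $p<k\le2L$ the number $X_k(x)$ is within $O(L^{-4})$ of the number $\psi(c_k)$ for the slope $s$. (The constant $\fm$ drops out of $\psi$ because $\sum\alpha_j=0$.) So \eqref{Close} holds.

The excluded slopes have total measure $O(L^{-\kappa})$. We apply the Borel--Cantelli lemma along $L=\lfloor(1+\eta_2)^j\rfloor$. For a given $s$ we have $s_0\to s$ as $j\to\infty$, and $v$ is continuous on $S$. So the ratios of successive values of $t_0$ tend to $\sqrt{1+\eta_2}$, and the intervals $\cI$ cover a half line. The same continuity gives the bounds involving $v$ and $V$ for the slope $s$.
\end{proof}

\section{Dynamics of the mean field.}\label{Dynamics}

From now on $s$, $\eps$, $L$, $X_k$ and $n_*$ are as in Proposition \ref{Levels}, and $\eps$ is small. In particular $L^{-0.51}\le\eps\le L^{-1/2}$. All statements of this section concern an arbitrary field $u$. Put
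$$\|u\|_n=\Big(\sum_{k\ge0}R^{-2k}|u_{n-k}|^2\Big)^{1/2}.$$
If $G$ is holomorphic near the disc $|z|\le R$, then Parseval's identity gives
\begin{equation}\label{Parseval}
\|G*u\|_n\le\max_{|z|=R}|G|\;\|u\|_n .
\end{equation}

\subsection{Stable levels are barriers.}

\begin{lemma}\label{Barrier}
Let $\ell\le2L$ be stable.

(a) If $e\equiv0$ and $\sup|u_j|\le s^{-\ell}$, then $\sup|u_j|\le s^{-\ell-1}$.

(b) Suppose that $|u_j|\le s^{-\ell}L^{-2}$ for $n-H<j\le n$ and $|e_j|\le s^{-\ell}e^{-p}$ for $n<j\le n'$. Then $|u_j|\le s^{-\ell}$ for $n<j\le n'$, and $|u_j|\le s^{-\ell}L^{-2}$ for $n+L^4\le j\le n'$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|_j'$ be the norm defined with $R'=\exp(L^{-3})$ in place of $R$. On $|z|\le R'$ we have $|F_\ell'|\le CL^2$, and hence $|\Delta_\ell|\ge\eps L^{0.01}/2$. By \eqref{Parseval},
\begin{equation}\label{Invert}
\eps L^{0.01}\|u\|_j'\le2\|\Delta_\ell*u\|_j'.
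\end{equation}

(a) Proposition \ref{Expansion} with $q=p$ bounds the right side by $C\eps p\|u\|_j'+CL^{3/2}s^{-\ell}e^{-p}$. The first term can be absorbed in the left side. So $|u_j|\le L^3s^{-\ell}e^{-p}$ for all $j$.

(b) We argue by induction on $j$, so that Proposition \ref{Expansion} applies at all times in $(n,j]$. Apply \eqref{Invert} to the field with its values at times $\le n-H$ replaced by zero. Since $H>3L$, this changes neither of the two convolutions in Proposition \ref{Expansion} at times after $n$. The part of $\Delta_\ell*u$ up to time $n$ now has $\ell^2$ norm at most $C\sqrt Hs^{-\ell}L^{-2}$. Absorbing as before, we get
$$|u_j|\le C\eps^{-1}s^{-\ell}\big(\sqrt HL^{-2}e^{-(j-n)/L^3}+L^{3/2}e^{-p}\big).$$
This implies both claims.
\end{proof}

\subsection{The resonant mode.}
Let $\ell\le n_*$ be unstable. Define the polynomial $Q(z)=\Delta_\ell(z)/(1-z/z_\ell)$, and put
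$$w=\Delta_\ell*u,\qquad a=Q*u,\qquad W_n=\sqrt H\,\|w\|_n,\qquad Z_n=|a_n|+W_n.$$
Then
\begin{equation}\label{Mode}
a_n=a_{n-1}/z_\ell+w_n.
\end{equation}
The number $\beta=-1/(z_\ell\Delta_\ell'(z_\ell))$ satisfies $|\beta|\le C/L$.

\begin{lemma}\label{Decompose}
Fix $n$ and let $U_j=2\re(\beta z_\ell^{\,n-j}a_n)$. Then
$$\|u-U\|_n\le\frac{C\sqrt H}LW_n,\qquad\|u\|_n\le\frac{C\sqrt H}LZ_n,\qquad Z_n\le C\sqrt H\,\|u\|_n.$$
\end{lemma}

\begin{proof}
By Proposition \ref{Levels}(c),
$$\frac1{\Delta_\ell(z)}=\frac\beta{1-z/z_\ell}+\frac{\bar\beta}{1-z/\bar z_\ell}+G(z),$$
where $G$ is holomorphic near $|z|\le R$, and $|G|\le CH/L$ on $|z|=R$. Hence $u=2\re(\beta a)+G*w$. Solving \eqref{Mode} backwards and using Young's inequality, we see that the sequence $a_j-z_\ell^{\,n-j}a_n$ has norm at most $CH\|w\|_n$. Together with \eqref{Parseval} this proves the first inequality. The second follows, since $\|U\|_n\le C\sqrt H|a_n|/L$.

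For the third, $|\Delta_\ell|\le C$ gives $W_n\le C\sqrt H\|u\|_n$. It also shows that the mean of $|Q|^2$ over $|z|=R$ is $O(H)$. So $|a_n|\le C\sqrt H\|u\|_n$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The trapping region.}\label{TrapSection}
Until the proof of Theorem \ref{Main}, the quantities $a$, $w$, $W$ and $Z$ refer to $\ell=n_*$. Write
$$z_*=z_{n_*},\qquad\theta_*=\theta_{n_*},\qquad\delta=s^{-n_*},$$
and fix a stable level $n_1\in[n_*-2L^{0.1},n_*-L^{0.1}]$. For a sequence $f$ and a block of times $(n,n+H]$ let
$$[f]=\Big(H\sum_{n<j\le n+H}f_j^2\Big)^{1/2}.$$
By \eqref{Mode} and the definition of $W$,
\begin{equation}\label{Step}
|a_{n+H}-z_*^{-H}a_n|\le2[w],\qquad W_{n+H}\le e^{-1}W_n+[w].
\end{equation}

\begin{lemma}\label{Block}
Suppose that $|u_j|\le s^{-n_1}$ for $n-H<j\le n+H$.

(a) We have $[w-e]\le L^{-0.2}(Z_n+[e])+\delta e^{-9p}$. If $Z_n+[e]\le10\delta$, then $L^{-0.2}$ can be replaced by $L^{-0.39}$.

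(b) If $W_n\le2|a_n|$, $|a_n|\ge\delta e^{-3p}$ and $[e]\le L^{-1/2}|a_n|$, then
$$W_{n+H}\le2|a_{n+H}|,\qquad|a_{n+H}|\ge\min\big(\delta,(1+L^{-0.39})|a_n|\big).$$
\end{lemma}

\begin{proof}
(a) By Lemma \ref{Decompose} and \eqref{Step}, $\|u\|_{n+H}\le C\sqrt H(Z_n+[w])/L$. Apply Proposition \ref{Expansion} with $\ell=n_1$, $\ell'=n_*$ and $q=10L^{0.1}$. By Young's inequality,
$$[w-e]\le C\eps q\,\frac HL\,(Z_n+[w])+Hs^{-\ell}e^{-q}.$$
Here $\eps qH/L\le CL^{-0.3}$, and the first claim follows. If $Z_n+[e]\le10\delta$, it yields $\|u\|_{n+H}\le CL^{-0.45}\delta$. Then $|u_j|\le\delta$ on $(n-H,n+H]$, and we can repeat the estimate with $\ell=n_*$ and $q=10p$.

(b) If $|a_n|\le3\delta$, part (a) gives $[w]\le5L^{-0.39}|a_n|$. Since $|z_*|^{-H}\ge1+L^{-0.385}$, we get $|a_{n+H}|\ge(1+L^{-0.39})|a_n|$. If $|a_n|>3\delta$, then $[w]\le5L^{-0.2}|a_n|$, and so $|a_{n+H}|\ge|a_n|/2>\delta$. In both cases $W_{n+H}\le|a_n|\le2|a_{n+H}|$.
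\end{proof}

Let $M=L^4H$, and define the set of fields
$$\cT_n=\Big\{|a_n|\ge\delta,\quad W_n\le2|a_n|,\quad\max_{n-H<j\le n}|u_j|\le s^{-n_1}L^{-2}\Big\}.$$
Lemma \ref{Barrier}(b) with $\ell=n_1$, and Lemma \ref{Block}(b) applied to successive blocks, give the following.

\begin{corollary}\label{Trap}
If $u\in\cT_0$ and $|e_j|\le\delta e^{-p}$ for $0<j\le M$, then $u\in\cT_M$.
\end{corollary}

\section{Large finite systems.}\label{Finite}

\subsection{Local product structure.}
We begin by showing that an a.c.i.m.\ is close to a mixture of product measures, in a sense strong enough to control exponentially rare events. The proof is a Lasota--Yorke inequality for mixed volumes. Its first order case corresponds to the uniform variation bound of \cite{Ke2}. By a \emph{cube} we mean a product of $N$ subintervals of $J$ of length $N^{-2}$.

\begin{lemma}\label{Sandwich}
Let $\mu$ be an a.c.i.m.\ of \eqref{Model}, written in the variables $y$, and let $N$ be large. Then $\nu^-\le\mu\le\nu^+$, where $\nu^\pm$ are positive mixtures of uniform distributions on cubes, with total masses $1+O(1/N)$.
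\end{lemma}

\begin{proof}
For a convex body $P$ and vectors $\xi_1,\dots,\xi_j$, let $\pi(P;\xi_1,\dots,\xi_j)$ be the coefficient of $r_1\cdots r_j$ in $\vol(P+\sum r_i[0,\xi_i])$. It is a multiple of a mixed volume. We use the following standard properties \cite[Chapter 5]{Schn}. It is a seminorm in each $\xi_i$. It vanishes if the $\xi_i$ are linearly dependent. It is multiplied by $|\det A|$ when a linear map $A$ is applied to $P$ and to all $\xi_i$.

Let $\bb_i$ be the coordinate vectors. For $I\subset\{1,\dots,N\}$, the number $\pi_I(P)=\pi(P;(\bb_i)_{i\in I})$ is the volume of the projection of $P$ which forgets the coordinates in $I$, and
\begin{equation}\label{Steiner}
\vol\Big(P+r\sum_{i\in I}[0,\bb_i]\Big)=\sum_{I'\subset I}r^{|I'|}\pi_{I'}(P).
\end{equation}
Call a probability density \emph{$\kappa$-regular} if it is a positive mixture $\int\mathbf 1_P\,d\lambda(P)$ of indicators of polytopes in the phase space, with $\int\pi_I\,d\lambda\le\kappa^{|I|}$ for all $I$. We claim that its image under $\bT^2$ is then $\kappa'$-regular, where
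\begin{equation}\label{LY}
\kappa'=2s^{-2}e^{3\eps}(\kappa+10).
\end{equation}

First cut every $P$ by a cubical grid of mesh $1/10$, and average over the translations of the grid. In each fibre of the projection defining $\pi_I$, the mean number of cells met is $10^{|I|}$ times the volume of the sum of the fibre and a cell. By \eqref{Steiner}, the mean of $\sum\pi_I$ over the pieces is $\sum_{I'\subset I}10^{|I\setminus I'|}\pi_{I'}(P)$. So the new representation has constant $\kappa+10$.

Next, a cut along $y_i=0$ preserves $\sum\pi_I$ if $i\notin I$, and at most doubles it if $i\in I$. On the orthant with sign vector $\mathbf s$, the map $\bT$ is affine. Its linear part $A$ satisfies
$$A^{-1}\bb_i=-\frac1s\Big(\mathbf s_i\bb_i-\frac{\eps}{(s+\eps)N}\,\mathbf s\Big).$$
Let $P$ lie in this orthant and let $|I|=j$. Expand $\pi(P;(A^{-1}\bb_i)_{i\in I})$ by subadditivity. The terms which contain $\mathbf s$ twice vanish. Writing $\mathbf s$ in coordinates in the other terms, we get
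$$|\det A|^{-1}\pi_I(AP)\le s^{-j}\sum_{|I'|=j}(\mathrm{Id}+B)_{II'}\,\pi_{I'}(P).$$
Here $B$ is a nonnegative matrix which does not depend on $P$ or on the orthant. Its row sums are at most $\eps j$, and $B_{II'}=0$ unless $|I'\setminus I|\le1$.

Now let $P$ lie in one cell of the grid, and let $E$ be the set of $i$ such that $P$ meets $y_i=0$. For $i\in E$ the set $\bT(P)$ lies in $y_i>1/2$. So the first application of $\bT$ cuts only coordinates in $E$, and the second only coordinates outside $E$. Moreover,
$$|I'\setminus E|+|I''\cap E|\le j+|I''\setminus I'|\qquad\text{if }|I'|=|I''|=j.$$
Hence the weighted sum of $\pi_I$ over the pieces of $\bT^2(P)$ is at most
$$(2s^{-2})^j\sum_{I''}\big((\mathrm{Id}+B)(\mathrm{Id}+2B)\big)_{II''}\,\pi_{I''}(P).$$
The last matrix does not depend on $E$, and its row sums are at most $e^{3\eps j}$. This proves \eqref{LY}.

For small $\eps$ the recursion \eqref{LY} is a contraction. Approximate $\mu$ in total variation by finite mixtures of boxes, and apply a high even power of $\bT$. We see that $\mu$ is a limit of $\kappa$-regular densities, with $\kappa$ independent of $N$.

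Let $r=N^{-2}$, and let $\mathcal U$ be the uniform distribution on $[0,r]^N$. Put $P^+=P-[0,r]^N$ and $P^-=\{y:y+[0,r]^N\subset P\}$. Then
$$\mathbf 1_{P^-}*\mathcal U\le\mathbf 1_P\le\mathbf 1_{P^+}*\mathcal U.$$
By \eqref{Steiner}, $\int\vol P^+\,d\lambda\le(1+\kappa r)^N$. Eroding $P$ in one direction at a time gives $\vol P^-\ge\vol P-r\sum_i\pi_{\{i\}}(P)$. So $\int\vol P^-\,d\lambda\ge1-\kappa Nr$. It remains to take weak limits of the two mixtures.
\end{proof}

\subsection{Leaving the trap.}
Let $\PP_N$ be the law of the stationary field $u$ defined by \eqref{Normal} and $\mu_N$. In what follows $\eps$ is fixed while $N\to\infty$. Quantities which tend to zero in this limit are denoted by $o_N(1)$, and $o(N)$ refers to the same limit. Other symbols $o(\cdot)$ refer to $\eps\to0$.

Fix a cube $\cC=\prod\cC_i$. For a prescribed field $\omega$, let $T_\omega^j=T_{\omega_{j-1}}\cdots T_{\omega_0}$, and let $m_j(\omega)$ be the mean of $\frac1N\sum_i\phi(T_\omega^jy_i)$ over $y\in\cC$. Choose $k_0=O(\log N)$ with $N^2\gamma^{k_0}\le1/N$. By Lemma \ref{Memory}, for $j\ge k_0$ the images under $T_\omega^j$ of $\rho$ and of the uniform density on $\cC_i$ differ by $O(1/N)$ in $BV$. Hence
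\begin{equation}\label{Mean}
\eps m_j(\omega)=\cK_j(\omega)+O(1/N)\qquad(j\ge k_0),
\end{equation}
whatever the values of $\omega$ at negative times.

\begin{lemma}\label{Upper}
For each $r>0$ we have $\PP_N(|e_0|>r)\le\exp(-Nr^2+o(N))$.
\end{lemma}

\begin{proof}
Let $y$ be uniform in $\cC$. For fixed $\omega$ the variables $\phi(T_\omega^{k_0}y_i)$ are independent, and they take values in an interval of length less than $2$. By Hoeffding's inequality, their average deviates from $m_{k_0}(\omega)$ by more than $r/(2\eps)$ with probability at most $2e^{-Nr^2}$. These variables are $N^C$-Lipschitz functions of $\omega_0,\dots,\omega_{k_0-1}$. So a net of cardinality $\exp(C\log^2N)$ controls all $\omega$ up to an error $1/N$. In particular it controls the field generated by $y$ itself. Now use \eqref{Mean}, the bound $\mu_N\le\nu^+$, and stationarity.
\end{proof}

By stationarity, Corollary \ref{Trap} and Lemma \ref{Upper},
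\begin{equation}\label{Exit}
\PP_N(\cT_M\setminus\cT_0)=\PP_N(\cT_0\setminus\cT_M)\le\exp\big(-N\delta^2e^{-2p}+o(N)\big).
\end{equation}

\subsection{Entering the trap.}

\begin{proposition}\label{NoRest}
Let $\xi=\delta e^{-2p}$. Then $\PP_N(\|u\|_0\le\eps\xi)\to0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Suppose that these probabilities stay above a positive number along a subsequence. We will show that a resonant fluctuation of size $\xi$ leads into the trap, and that this happens too often for \eqref{Exit}.

Choose $k\geq k_0$, $k\le C\log N$, with $2^{k_0}\gamma^k\le N^{-5}$. Here $C$ does not depend on $\eps$. Let $u(y)$ denote the field generated by $y$ at the times $0,\dots,k+M$. Call $y$ \emph{quiet} if this field, extended by zero, has $\|u(y)\|_k\le\eps\xi$. By stationarity and Lemma \ref{Sandwich}, the $\nu^-$-measure of the quiet points stays bounded away from zero.

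\smallskip
\emph{Step 1. Tilted measures.} Fix a cube $\cC$. For a prescribed field $\omega$ put
$$\Psi_\omega=\xi\sum_{j=1}^H\cos(j\theta_*)\,\phi\circ T_\omega^{k+j}.$$
Let $g_{\omega,i}$ be $1+\Psi_\omega$ divided by its mean over $\cC_i$. Then $|g_{\omega,i}-1|\le CH\xi$. So the mean of $g_{\omega,i}\log g_{\omega,i}$ over $\cC_i$ is at most $CH^2\xi^2$.

Let $\Lambda_{\omega,i}$ be the increasing homeomorphism of $\cC_i$ with derivative $g_{\omega,i}$. By Lemma \ref{Memory}, $\int_I\Psi_\omega=|I|\int\Psi_\omega\rho+O(\gamma^k)$ for every interval $I$. Therefore
\begin{equation}\label{Displace}
|\Lambda_{\omega,i}-\mathrm{id}|\le C\gamma^k.
\end{equation}

If $x$ is uniform in $\cC$, the points $y_i=\Lambda_{\omega,i}^{-1}(x_i)$ are independent, with densities $g_{\omega,i}$ relative to the uniform distributions. For $j\ge k_0$ the expectation of $\frac1N\sum\phi(T_\omega^jy_i)$ equals $m_j(\omega)+B_j(\omega)+O(1/N)$, where
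$$B_j(\omega)=\frac{\Cov_\rho(\Psi_\omega,\phi\circ T_\omega^j)}{1+\int\Psi_\omega\rho}.$$
By Lemma \ref{Memory}, the covariance of $\phi\circ T_\omega^i$ and $\phi\circ T_\omega^j$ is $O(\gamma^{|i-j|})$. As $\eps\to0$, it approaches the corresponding covariance for $T$, uniformly in $i$, $j$ and $\omega$. Hence
\begin{equation}\label{KickTail}
|B_j|\le C\xi\gamma^{\dist(j,[k,k+H])},
\end{equation}
and, for $1\le j\le H$,
\begin{equation}\label{Kick}
B_{k+j}=\xi\big(\sigma(\theta_*)\cos j\theta_*+O(\gamma^{\min(j,H-j)})+o(1)\big).
\end{equation}

Call $x\in\cC$ \emph{typical} if, for all $\omega$ and all $j\le k+M$, the averages over $i$ of the three quantities
$$\phi(T_\omega^jx_i),\qquad\phi(T_\omega^j\Lambda_{\omega,i}^{-1}x_i),\qquad\log g_{\omega,i}(\Lambda_{\omega,i}^{-1}x_i)$$
are within $N^{-1/3}$ of their expectations. These quantities are bounded and $N^C$-Lipschitz in $\omega$. As in Lemma \ref{Upper}, the typical points fill all but a fraction $\exp(C\log^2N-cN^{1/3})$ of the cube.

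\smallskip
\emph{Step 2. A self-consistent change of variables.} Define $\Lambda:\cC\to\cC$ by
$$\Lambda(y)_i=\Lambda_{u(y),i}(y_i).$$
This map is $N^C$-Lipschitz and preserves every face of the cube. So it is onto, by the Poincar\'e--Miranda theorem. At almost every $y$ its derivative agrees with the diagonal matrix $(g_{u(y),i}(y_i))$ on the kernel of the derivative of $y\mapsto u(y)$. This kernel has codimension $O(\log N)$. Thus
$$|\det D\Lambda(y)|\le\exp(C\log^2N)\prod_ig_{u(y),i}(y_i).$$
Let $\cG$ be the set of quiet typical points of $\cC$. If $\Lambda(y)\in\cG$, the product is at most $\exp(CNH^2\xi^2+N^{2/3})$. By the area formula,
\begin{equation}\label{Area}
\vol(\Lambda^{-1}\cG)\ge\exp\big(-CNH^2\xi^2-o(N)\big)\vol(\cG).
\end{equation}

\smallskip
\emph{Step 3. The field is small at time $k$.} Let $x=\Lambda(y)\in\cG$. Write $u=u(y)$, extended arbitrarily to negative times, and let $d_j=|u_j-u_j(x)|$. Since $x$ is typical, \eqref{Mean} gives
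\begin{equation}\label{Defect}
e_j=\eps B_j(u)+O(N^{-1/3})\qquad(k_0\le j\le k+M).
\end{equation}
The map $\bT$ is $2$-Lipschitz in the maximum norm. So \eqref{Displace} gives $d_j\le N^{-4}$ for $j\le k_0$.

The image of the uniform density on $\cC_i$ has variation $O(N^2)$ before time $k_0$, and $O(1)$ afterwards. Changing one value of the field at a time, we obtain
$$|m_j(u)-m_j(u(x))|\le C\sum_{k_0\le i<j}d_i+O(1/N).$$
Together with typicality and \eqref{KickTail}, this gives
$$d_j\le C\eps\sum_{k_0\le i<j}d_i+C\eps\xi\gamma^{k-j}+CN^{-1/3}\qquad(k_0\le j\le k).$$
For small $\eps$ we have $\gamma(1+C\eps)<\sqrt\gamma$ and $(1+C\eps)^k\le N^{1/4}$. So Gronwall's inequality gives $d_j\le C\eps\xi\gamma^{k-j}+o_N(1)$. As $x$ is quiet, $\|u\|_k\le C\eps\xi$ for large $N$.

\smallskip
\emph{Step 4. The field enters the trap.} Put $E=\eps\xi H$, so that $\delta e^{-2p}\le E\le\delta e^{-p}$. By Lemma \ref{Decompose}, $Z_k\le CE/\sqrt H$. In particular $u\notin\cT_k$. By \eqref{Defect} and \eqref{KickTail}, Lemma \ref{Barrier}(b) applies on $(k,k+M]$ with $\ell=n_1$. It gives the hypothesis of Lemma \ref{Block} for all blocks in this range, and also the last condition in the definition of $\cT_{k+M}$.

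Consider the block $(k,k+H]$. By \eqref{Kick}, \eqref{Defect} and Lemma \ref{Block}(a), the sequence $w_{k+j}$ differs from $\eps\xi\sigma(\theta_*)\cos j\theta_*$ by $o(E)$ in the norm $[\cdot]$. Recall that $|z_*|^H\to1$, that $H\sin\theta_*\to\infty$, and that $\sigma(\theta_*)\ge cv(\theta_*)\ge c$. From \eqref{Mode} and \eqref{Step} we obtain
$$|a_{k+H}|=\Big(\frac12+o(1)\Big)\sigma(\theta_*)E,\qquad W_{k+H}\le\Big(\frac1{\sqrt2}+o(1)\Big)\sigma(\theta_*)E.$$
Thus $W_{k+H}\le2|a_{k+H}|$. On each later block, $[e]\le CE/\sqrt H\le CL^{-0.55}E$ by \eqref{KickTail}. So Lemma \ref{Block}(b) applies successively to the remaining $L^4-1$ blocks, and it shows that $u\in\cT_{k+M}$.

\smallskip
Integrating \eqref{Area} over the cubes which make up $\nu^-\le\mu_N$, we get
$$\PP_N(\cT_{k+M}\setminus\cT_k)\ge\exp\big(-CNH^2\delta^2e^{-4p}-o(N)\big)$$
along our subsequence. Since $CH^2e^{-2p}<1$, this contradicts \eqref{Exit}.
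\end{proof}

\subsection{Harmonic motion.}

\begin{proof}[Proof of Theorem \ref{Main}]
By \eqref{Normal}, it suffices to prove the corresponding statements for a field $u$ whose law is a weak limit of the measures $\PP_N$. The functions $e_n$ and $\|u\|_n$ are continuous. So Lemma \ref{Upper}, Proposition \ref{NoRest} and Poincar\'e recurrence show that almost surely
$$e\equiv0,\qquad\inf_n\|u\|_n\ge\eps\delta e^{-2p},\qquad\limsup_{j\to\infty}|u_j|=\sup_j|u_j|.$$
Fix such a field, and define $\ell$ by $s^{-\ell-1}<\sup|u_j|\le s^{-\ell}$. Then $\ell\le n_*+Cp$, and $\ell$ is unstable by Lemma \ref{Barrier}(a). Thus $\ell'=\min(\ell,n_*)$ is unstable, and $|\ell'-L|\le\eta L$.

We claim that
\begin{equation}\label{Band}
\|u\|_n\ge s^{-\ell-4L^{0.1}}\qquad\text{for all }n.
\end{equation}
If $\ell\ge n_*-3L^{0.1}$, this follows from the lower bound above. Otherwise there is a stable level $\ell_1\in[\ell+1,\ell+1+L^{0.1}]$. If \eqref{Band} failed at time $n$, Lemma \ref{Barrier}(b) would give $|u_j|\le s^{-\ell_1}\le s^{-\ell-1}$ for all $j>n$. This contradicts recurrence.

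Apply Proposition \ref{Expansion} with $q=10L^{0.1}$. In view of \eqref{Band},
$$\|\Delta_{\ell'}*u\|_n\le C\eps L^{0.1}\|u\|_n\qquad\text{for all }n.$$
Now use Lemma \ref{Decompose} at the level $\ell'$, and put $A_n=2|\beta a_n|$ and $\theta=\theta_{\ell'}$. We obtain $\|u-U\|_n\le C\eps L^{0.2}\|u\|_n$, and therefore
$$cA_n\le\|u\|_n\le2\|U\|_n\le C\sqrt HA_n.$$
For $n-K<j\le n$ and a suitable phase $\varphi_n$,
$$U_j=A_n\cos(j\theta+\varphi_n)+O(A_nKL^{-1.4}).$$
Since $K\le H$, the mean square error in (A) is at most
$$CA_n^2\big(\eps^2L^{0.4}H/K+K^2L^{-2.8}\big)\le\eps^{1/2}A_n^2.$$
Next, $v(\theta)\ge(1-2\eta)V$ by Proposition \ref{Levels}(c). Finally, \eqref{Band} gives $\log A_n=-\ell'\log s+O(L^{0.1})$, and
$$\ell'=(1+O(\eta))L=\frac{1+O(\eta)}{2V\eps^2|\log\eps|}.$$
The passage from $u$ to $h$ changes $\log A_n$ by $O(|\log\eps|)$. Since $\eta$ is arbitrary, (B) and (C) follow.
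\end{proof}

\begin{proof}[Proof of Corollary \ref{Variance}]
Since $h$ is bounded, every limit point of $\Var_{\mu_N}(h)$ is the variance of a limit mean field. By (A) and stationarity, this variance is at most $2\,\EE A_0^2$. It is at least the expected empirical variance of $h_{1-K},\dots,h_0$. We have $K\sin\theta\ge KL^{-0.02}\to\infty$, so by (A) the empirical variance is at least $A_0^2/4$. It remains to apply (C).
\end{proof}

\end{document}
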